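\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Rist{Rist}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\dist{dist}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\gen{\langle}{\rangle}
\newcommand*\Grig{{\mathcal G}}
\newcommand*\level[1]{\mathcal L_{#1}}
\newcommand*\Z{\mathbf Z}
\title{Quasi-isometries of branch groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The subgroup induction property determines the finitely generated subgroups of the first Grigorchuk group and of the torsion GGS groups up to commensurability. We study these groups up to quasi-isometry. We show that every quasi-isometry between them induces a homeomorphism of the boundaries of their trees and splits as a product over every level.

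Our main application is that every finitely generated group quasi-isometric to the first Grigorchuk group is a torsion group which, modulo a locally finite normal subgroup, has finite index in a finite product of just infinite branch groups. We also prove that a just infinite group quasi-isometric to a Gupta--Sidki $p$-group with $p\geq5$ is branch, and that the first Grigorchuk group and the Gupta--Sidki groups lie in pairwise distinct quasi-isometry classes.
\end{abstract}

\section{Introduction}
The first Grigorchuk group $\Grig$ and the torsion GGS groups, among them the Gupta--Sidki groups $G_p$, are well understood up to commensurability. Grigorchuk and Wilson~\cite{GW} proved that the infinite finitely generated subgroups of $\Grig$ form one commensurability class, and Garrido~\cite{Gar} treated $G_3$. Francoeur and Leemann~\cite{FL} established the underlying \emph{subgroup induction property} for all torsion GGS groups. They showed that a finitely generated self-replicating branch group $G$ with this property is torsion and just infinite, and that its infinite finitely generated subgroups are commensurable with direct powers of $G$; see also~\cite{FGLN}. Moreover, the boundary of the tree can be recovered from the abstract group~\cite{LN}, and the abstract commensurator of $\Grig$ is known~\cite{Rov}.

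Much less is known up to quasi-isometry. The information available comes from general invariants, above all from growth~\cite{Gri84,EZ}. Intermediate growth, however, does not imply any of the properties just mentioned: it also occurs for torsion-free groups~\cite{Gri85} and for simple groups~\cite{Nek}. To our knowledge, it was not known whether a group of either kind could be quasi-isometric to $\Grig$. We show that much of the algebraic structure of $\Grig$ is forced by its geometry.

\begin{theorem}\label{Thm:Grig}
Let $\Gamma$ be a finitely generated group quasi-isometric to the first Grigorchuk group. Then $\Gamma$ is a torsion group. Moreover, $\Gamma$ has a locally finite normal subgroup $Q$ such that $\Gamma/Q$ embeds with finite index in a direct product of finitely many just infinite branch groups.
\end{theorem}

The subgroup $Q$ cannot be omitted, since $\Grig$ has finite central extensions that are not residually finite~\cite{Ers}.

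The branch structure is also a geometric feature of infinitely many GGS groups. We call a GGS group \emph{asymmetric} if the support of its defining vector is not symmetric (see Section~\ref{Sec:Reminders}). Examples are the groups $G_p$ with $p\geq5$ and the Fabrykowski--Gupta group.

\begin{theorem}\label{Thm:Branch}
Let $G\leq\Aut(T)$ be $\Grig$ or an asymmetric GGS group, and let $\Gamma$ be a finitely generated group quasi-isometric to $G$. Then $\Gamma$ acts on $\partial T$ by uniformly bi-Lipschitz homeomorphisms, and the kernel $Q$ is the largest locally finite normal subgroup of $\Gamma$. The quotient $\Gamma/Q$ is residually finite. For every $n$, the rigid stabilizers in $\Gamma/Q$ of the cylinders of level $n$ are infinite and generate a subgroup of finite index. If $\Gamma$ is just infinite, then it is a branch group.
\end{theorem}

Both results rest on a coarse analogue of the reconstruction theorem of~\cite{LN}. If $G$ is one of our groups, then $G^k$ is quasi-isometric to a product of copies of $G$ indexed by any level of $k$ copies of the tree. Each clopen subset $U$ of the boundary of these trees thus defines a coarse direct factor of $G^k$.

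\begin{theorem}\label{Thm:Boundary}
Let each of $G$ and $G'$ be $\Grig$ or a branch GGS group. Every quasi-isometry $f\colon G^j\to (G')^k$ induces a homeomorphism $\partial f$ between the boundaries. For every clopen set $U$, the map $f$ descends to a quasi-isometry from the factor defined by $U$ to the factor defined by $\partial f(U)$.
\end{theorem}

By~\cite{GW,FL}, this applies to all infinite finitely generated subgroups of $\Grig$ and of the torsion GGS groups. It allows us to tell the classical examples apart.

\begin{theorem}\label{Thm:Distinct}
No two of the groups $\Grig,G_3,G_5,G_7,\dots$ are quasi-isometric. More generally, no two of them contain quasi-isometric infinite finitely generated subgroups.
\end{theorem}

These results stop short of quasi-isometric rigidity in the strict sense. We do not know whether $Q$ is always finite, nor whether $\Gamma/Q$ is commensurable with $\Grig$ in Theorem~\ref{Thm:Grig}.

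Let us describe the method. After its short loops have been filled, the Cayley graph of $G$ has as fundamental group a direct product of free groups, with one factor for each vertex of a level. A quasi-isometry must respect these factors, and this gives the boundary map. For the groups of Theorem~\ref{Thm:Branch}, the induced quasi-isometries of the factors have constants that do not depend on the level. Length reduction, the usual tool for elements of $G$, can then be applied to arbitrary quasi-actions on $G$.

Several ingredients come from earlier work. The approximation of $\Grig$ by virtual products of free groups is due to Grigorchuk and de la Harpe~\cite{GH}; see also~\cite{BGH}. Loops in Cayley graphs have served to study quasi-isometries of other infinitely presented groups and of box spaces~\cite{Bow,DK,GT}. The model for Theorem~\ref{Thm:Boundary} is the splitting theorem of Kapovich, Kleiner and Leeb~\cite{KKL}. Further debts are indicated where they occur.

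\paragraph{Organisation}
Section~\ref{Sec:Reminders} fixes notation. In Section~\ref{Sec:Covers} we define free covers and tight free covers and derive their consequences. In Section~\ref{Sec:Examples} we construct such covers for $\Grig$ and for the GGS groups and prove the four theorems above.

\section{Reminders on branch groups and quasi-isometries}\label{Sec:Reminders}
Let $p$ be a prime, let $X=\Z/p\Z$ and let $T$ be the tree of finite words over $X$. We write $\level n$ for its $n$th level and $\partial T$ for its boundary. The \emph{cylinder} $\partial T_v$ is the set of rays through $v$. Two rays whose longest common prefix has length $n$ are at distance $2^{-n}$.

For $g\in\Aut(T)$, we write $g_v$ for the section of $g$ at $g^{-1}v$ and call it the \emph{coordinate} of $g$ at $v$. With this convention,
\begin{equation}\label{Eq:Cocycle}
(gh)_v=g_v\,h_{g^{-1}v}\qquad\text{and}\qquad g_{vw}=(g_v)_w.
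\end{equation}
A group $G\leq\Aut(T)$ is \emph{self-similar} if it contains the coordinates of its elements. It then embeds in $G\wr\Sym(X)=G^X\rtimes\Sym(X)$.

In a group of homeomorphisms, the \emph{rigid stabilizer} $\Rist(U)$ consists of the elements that are trivial outside $U$. A \emph{branch group} is a level-transitive group of automorphisms of a spherically homogeneous rooted tree in which, for each level, the rigid stabilizers of the cylinders generate a subgroup of finite index. Finitely generated torsion branch groups are just infinite~\cite[Theorem~4]{Gri00}.

Let $a$ be the automorphism that adds $1$ to the first letter. For $p=2$, the group $\Grig$ is generated by $a$ and the elements
\[b=(c,a),\qquad c=(d,a),\qquad d=(b,1).\]
For $p$ odd, the GGS group with non-zero defining vector $(e_1,\dots,e_{p-1})\in\mathbf F_p^{p-1}$ is generated by $a$ and $b=(b,a^{e_1},\dots,a^{e_{p-1}})$. Indices are read modulo $p$. This group is branch exactly when the vector is not constant, and torsion exactly when $\sum e_i=0$; see~\cite[Section~4.1]{FL}. We call it \emph{asymmetric} if $e_i=0\neq e_{-i}$ for some $i\neq0$. The group $G_p$ has vector $(1,-1,0,\dots,0)$.

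Finitely generated groups carry left-invariant word metrics, and $\abs x=\dist(1,x)$. For $L\geq1$, an \emph{$L$-quasi-isometry} is an $L$-Lipschitz map $f$ for which there is an $L$-Lipschitz map $\bar f$ such that $f\bar f$ and $\bar ff$ are within distance $L$ of the identity. Since word metrics are integer-valued, every quasi-isometry is of this form. We extend such maps to Cayley graphs by sending edges to geodesics.

An \emph{$L$-quasi-action} of a group $\Delta$ on $G$ is a family of $L$-Lipschitz maps $x\mapsto\delta\cdot x$ such that $1\cdot x=x$ and $\dist(\gamma\cdot(\delta\cdot x),(\gamma\delta)\cdot x)\leq L$. A finitely generated group $\Gamma$ quasi-isometric to $G$ has a quasi-action on $G$ for which $\gamma\mapsto\gamma\cdot1$ is a quasi-isometry.

\section{Free covers}\label{Sec:Covers}
\subsection{Definitions and preliminaries}
\begin{definition}\label{Def:Cover}
Let $G\leq\Aut(T)$ be self-similar. A \emph{free cover} of $G$ consists of a virtually free group $F$ with a finite symmetric generating set, an epimorphism $F\to G$ with kernel $N$, and a homomorphism $\psi\colon F\to F\wr\Sym(X)$ lifting the embedding $G\to G\wr\Sym(X)$. We use $\psi$ and~\eqref{Eq:Cocycle} to define coordinates in $F$, and we require the following.
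\begin{enumerate}[(A)]
\item $N$ is a non-abelian free group and contains none of the generators.
\item $\psi(F)$ has finite index in $F\wr\Sym(X)$ and contains $N^X$. For each $x\in X$, the map $g\mapsto g_x$ sends the stabilizer of $x$ onto $F$.
\item $\abs{g_x}\leq(\abs g+1)/2$ for all $g\in F$ and $x\in X$.
\end{enumerate}
\end{definition}

Let $H=G^k$, with $k\geq1$. We generate $F^k$ and $H$ by the $k$ copies of the given generating set. Both groups act on $k$ disjoint copies of $T$. We keep the notation $\level n$, $\partial T_v$ and $x_v$ for this forest, and we write $\partial H$ for its boundary. All constants below may depend on the covers and on $k$.

Let $\Pi$ be the fundamental group of the Cayley graph of $H$, based at $1$. Reading the label of a loop gives an epimorphism $\Pi\to N^k$. Taking the coordinate at $v$ then gives a homomorphism $\Theta_v\colon\Pi\to N$. We put $\Theta_n=(\Theta_v)_{v\in\level n}$. A loop with an arbitrary base point defines a conjugacy class of $\Pi$.

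\begin{lemma}\label{Lemma:Basic}
Let $v\in\level n$.
\begin{enumerate}[(i)]
\item $\dist(x_v,y_v)<2^{-n}\dist(x,y)+1$, both in $F^k$ and in $H$.
\item The map $x\mapsto x_v$ sends $H$ onto $G$, and $x\mapsto(x_u)_{u\in\level n}$ is a quasi-isometry from $H$ to $G^{\level n}$.
\item The homomorphism $\Theta_n\colon\Pi\to N^{\level n}$ is onto.
\item The kernel of $\Theta_n$ contains all loops of length at most $2^n$. It is normally generated by loops of length at most some constant $\ell_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Iterating (C) gives $\abs{g_v}-1\leq2^{-n}(\abs g-1)$. Since $x_v^{-1}y_v=(x^{-1}y)_{x^{-1}v}$, this proves (i). By (B), the group $G$ has finite index in $G\wr\Sym(X)$, and (ii) follows by induction. An element of $\psi^{-1}(N^X)$ acts trivially on $T$, so $\psi(N)=N^X$. This gives (iii).

By (i), a loop of length at most $2^n$ has coordinates of length at most $1$ on $\level n$. They are trivial by (A). Let $R_n$ be the kernel of $N\to N^{X^n}$. The group $\psi(F)$ is finitely presented by (B), so $R_1=\ker\psi$ is the normal closure in $F$ of a finite set $R$. We have $R_{j+1}/R_j\cong R_1^{X^j}$, and the stabilizer in $F$ of a vertex $u$ acts on the factor at $u$ through all conjugations by elements of $F$. Hence $R_{j+1}$ is normally generated by $R_j$ together with, for each $u\in X^j$ and $r\in R$, one element of $N$ whose only non-trivial coordinate on $X^j$ is $r$, at $u$. These elements for $j<n$, taken in each of the $k$ factors, and the defining relators of $F^k$ normally generate $\ker\Theta_n$.
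\end{proof}

By (iii), there is a least number $\ell(n,t)$ with the following property. For every $u\in\level n$ and every $s\in N$ with $\abs s\leq t$, some element of $N^k$ of length at most $\ell(n,t)$ has coordinate $s$ at $u$ and trivial coordinates on the rest of $\level n$.

\begin{definition}
A free cover is \emph{tight} if there is a constant $C$ such that $\ell(n,t)\leq C2^nt$ for all $n\geq0$ and $t\geq1$.
\end{definition}

For a tight cover, the proof of (iv) shows that we may take $\ell_n=O(2^n)$, and we always do so.

A \emph{figure} $\alpha$ at $x\in H$ is an ordered pair of loops based at $x$. Its length $\abs\alpha$ is the larger of their lengths. Applying $\Theta_v$ gives a pair of elements of $N$ up to simultaneous conjugation in $N$, which we denote by $[\alpha]_v$. Explicitly, if $\tilde x\in F^k$ lifts $x$ and the loops have labels $\alpha^1,\alpha^2\in N^k$, then $[\alpha]_v$ is represented by
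\begin{equation}\label{Eq:Figure}
r_i=\tilde x_v\,(\alpha^i)_{x^{-1}v}\,\tilde x_v^{-1},\qquad i=1,2.
\end{equation}
By Lemma~\ref{Lemma:Basic}(iii), we can choose $\tilde x$ so that $\tilde x_v$ is any prescribed lift of $x_v$. We say that $\alpha$ is \emph{essential at $v$} if $r_1$ and $r_2$ do not commute. The class of an essential figure determines the coordinate of its base point up to bounded error.

\begin{lemma}\label{Lemma:Pin}
For every $t$ there is $C(t)$ with the following property. Let $v\in\level n$, and let $\alpha$ and $\beta$ be figures at $x$ and $y$ of length at most $t2^n$. If $\alpha$ is essential at $v$ and $[\alpha]_v=[\beta]_v$, then $\dist(x_v,y_v)\leq C(t)$.
\end{lemma}
\begin{proof}
Choose lifts $\tilde x$ and $\tilde y$ for which~\eqref{Eq:Figure} gives the same pair for $\alpha$ and for $\beta$. By Lemma~\ref{Lemma:Basic}(i), the element $\tilde x_v^{-1}\tilde y_v$ conjugates a non-commuting pair of elements of $N$ of length at most $t+1$ to another such pair. There are finitely many such pairs. Each of them generates a free group of rank two, and so has finite centralizer in the virtually free group $F$. Hence $\tilde x_v^{-1}\tilde y_v$ lies in a finite set that depends only on $t$.
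\end{proof}

\subsection{Consequences of the existence of a free cover}
Let $H$ and $H'$ be powers of two groups with free covers. Objects attached to $H'$ carry a prime where confusion is possible.

\begin{lemma}\label{Lemma:Homotopy}
Let $f_1$ and $f_2$ map the Cayley graph of $H$ to that of $H'$, sending vertices to vertices and edges to paths of length at most $A$. Suppose that $\dist(f_1(x),f_2(x))\leq A$ for all $x\in H$. If $2^m\geq4A$, then $[f_1\alpha]_w=[f_2\alpha]_w$ for every figure $\alpha$ and every $w\in\level m'$.
\end{lemma}
\begin{proof}
Join $f_1(x)$ to $f_2(x)$ by a geodesic for each $x$. Each edge of $H$ then gives a loop of length at most $4A$. The maps become homotopic once these loops are filled, and $\Theta_w$ kills these loops by Lemma~\ref{Lemma:Basic}(iv).
\end{proof}

\begin{proposition}\label{Prop:Split}
Let $f\colon H\to H'$ be an $L$-quasi-isometry, and suppose that $2^m\geq\max(L\ell_n,4L^2)$. For every $w\in\level m'$ there is a unique $v\in\level n$ such that $\Theta_w\circ f_*$ factors through $\Theta_v$. Moreover, for all $x,y\in H$,
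\begin{equation}\label{Eq:Split}
\dist\bigl(f(x)_w,f(y)_w\bigr)\leq C\bigl(\dist(x_v,y_v)+1\bigr),
\end{equation}
where $C$ depends only on $L$, $n$ and $m$. If both covers are tight, then $C$ depends only on $L$ and $m-n$.
\end{proposition}
Here $f_*\colon\Pi\to\Pi'$ is defined up to conjugation. We say that $w$ is \emph{attached} to $v$. In that case $[f\alpha]_w$ depends only on $[\alpha]_v$.
\begin{proof}
Fix two non-commuting elements of $N'$, of length at most $t_0$ say, and let $x\in H$. By~\eqref{Eq:Figure}, there is a figure $\beta$ at $f(x)$ that is essential at $w$ and has length at most $\ell'(m,t_0)$. Join $\bar f\beta$ to $x$ by a geodesic. This gives a figure $\alpha$ at $x$ with
\[\abs\alpha\leq L\ell'(m,t_0)+2L,\]
and $[f\alpha]_w=[\beta]_w$ by Lemma~\ref{Lemma:Homotopy}. In particular, the image $P$ of $\Theta_w\circ f_*$ is a non-abelian free group.

By Lemma~\ref{Lemma:Basic}(iv), the map $\Theta_w\circ f_*$ kills $\ker\Theta_n$. It therefore induces an epimorphism $N^{\level n}\to P$. The images of the direct factors are commuting normal subgroups of $P$. Two non-trivial normal subgroups of a non-abelian free group never commute, so exactly one factor has non-trivial image. This defines $v$.

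Now suppose that $\dist(x_v,y_v)\leq1$, and choose lifts with $\dist(\tilde x_v,\tilde y_v)\leq1$. Let $r_1,r_2$ be given by~\eqref{Eq:Figure} for the figure $\alpha$ above. The elements $\tilde y_v^{-1}r_i\tilde y_v$ of $N$ have length at most $t=2^{-n}\abs\alpha+3$. Realize them as the coordinates at $y^{-1}v$ of two loops of length at most $\ell(n,t)$. Read from $y$, these loops form a figure $\alpha'$ with $[\alpha']_v=[\alpha]_v$. Hence $[f\alpha']_w=[f\alpha]_w$, and this class is essential.

Lemma~\ref{Lemma:Pin} now bounds $\dist(f(x)_w,f(y)_w)$ in terms of $2^{-m}L\max(\abs\alpha,\abs{\alpha'})$. This number is bounded in terms of $L$, $n$ and $m$. If both covers are tight, then $2^{-n}\abs\alpha$, $t$ and $2^{-n}\abs{\alpha'}$ are in turn bounded in terms of $L$ and $m-n$ only. For arbitrary $x$ and $y$, we apply this bound along a sequence from $x$ to $y$ whose coordinates at $v$ follow a geodesic. Such a sequence exists by Lemma~\ref{Lemma:Basic}(ii).
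\end{proof}

Let $U\subseteq\partial H$ be a non-empty clopen set, and choose $n$ such that $U$ is a union of cylinders of level $n$. Put
\[\dist_U(x,y)=\max\{\dist(x_v,y_v)\mid v\in\level n,\ \partial T_v\subseteq U\}.\]
By Lemma~\ref{Lemma:Basic}(ii), another choice of $n$ changes this pseudometric only by multiplicative and additive constants. The space $(H,\dist_U)$ is the \emph{factor defined by $U$}. For any clopen partition of $\partial H$, the group $H$ is quasi-isometric to the product of the corresponding factors.

\begin{theorem}\label{Thm:BoundaryGeneral}
Every quasi-isometry $f\colon H\to H'$ induces a homeomorphism $\partial f\colon\partial H\to\partial H'$ with the following properties.
\begin{enumerate}[(i)]
\item Quasi-isometries at bounded distance induce the same homeomorphism, and $\partial(gf)=\partial g\,\partial f$.
\item If $w$ is attached to $v$, then $(\partial f)^{-1}(\partial T_w)\subseteq\partial T_v$.
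\item For each non-empty clopen set $U$, the map $f$ is a quasi-isometry from $(H,\dist_U)$ to $(H',\dist_{\partial f(U)})$.
\end{enumerate}
Left translations of $H$ induce the given action on $\partial H$.
\end{theorem}
\begin{proof}
If $u'$ is a descendant of $u$, then $\Theta_{u'}$ factors through $\Theta_u$. Let $\zeta\in\partial H'$. By the uniqueness in Proposition~\ref{Prop:Split}, all sufficiently long prefixes of $\zeta$ are attached to the same vertex $v_n\in\level n$, and $v_{n+1}$ is a child of $v_n$. These vertices form a ray $\tau_f(\zeta)$. The map $\tau_f$ is continuous, since $v_n$ depends only on a prefix of $\zeta$ of fixed length.

The vertex $v_n$ is characterized by the condition that $f_*(\ker\Theta_{v_n})\leq\ker\Theta_w$ for all sufficiently long prefixes $w$ of $\zeta$. By Lemma~\ref{Lemma:Homotopy}, it follows that $\tau_f$ is unchanged by a bounded perturbation of $f$, that $\tau_{gf}=\tau_f\tau_g$ and that $\tau_{\mathrm{id}}=\mathrm{id}$. Thus $\tau_f$ is a homeomorphism, and $\partial f=\tau_f^{-1}$ satisfies (i) and (ii). Applying~\eqref{Eq:Split} to $f$ and to $\bar f$ gives (iii). The last assertion follows from~\eqref{Eq:Figure}.
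\end{proof}

In particular, a quasi-action on $G$ induces a genuine action on $\partial T$. The next lemma shows that every quasi-action on $G$ has a coarse stabilizer, in the spirit of the discretisable quasi-actions of Margolis~\cite{Mar}. What matters to us is that the bounds depend only on $L$.

\begin{lemma}\label{Lemma:Discrete}
Let $G$ have a free cover. There are numbers $C(L)$ and $M(L,\rho)$ such that the following holds for every $L$-quasi-action of a group $\Delta$ on $G$.
\begin{enumerate}[(i)]
\item There is a subgroup $S\leq\Delta$ such that $\abs{s\cdot1}\leq C(L)$ for all $s\in S$ and such that, for every $\rho$, the set $\{\delta\mid\abs{\delta\cdot1}\leq\rho\}$ meets at most $M(L,\rho)$ left cosets of $S$.
\item If $\Delta\cdot1$ is unbounded and $\Sigma$ is any generating set of $\Delta$, then some product $\delta$ of at most $M(L,2)$ elements of $\Sigma^{\pm1}$ satisfies $\abs{\delta\cdot1}>2$.
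\end{enumerate}
\end{lemma}
\begin{proof}
Fix $m$ with $2^m\geq4L^2$, and a figure $\alpha$ at $1$ that is essential at every vertex of $\level m$. Declare that $\delta\sim\delta'$ if
\[[(\gamma\delta)\cdot\alpha]_w=[(\gamma\delta')\cdot\alpha]_w\qquad\text{for all }\gamma\in\Delta\text{ and }w\in\level m.\]
This equivalence relation is left-invariant, so its classes are the left cosets of a subgroup $S$. For $s\in S$, Lemma~\ref{Lemma:Pin} bounds all coordinates of $s\cdot1$ on $\level m$. Lemma~\ref{Lemma:Basic}(ii) then bounds $\abs{s\cdot1}$.

If the figures $\delta\cdot\alpha$ and $\delta'\cdot\alpha$ are equal, then $\delta\sim\delta'$ by Lemma~\ref{Lemma:Homotopy}. We may therefore take for $M(L,\rho)$ the number of figures of length at most $L\abs\alpha$ based in the ball of radius $\rho$. This proves (i).

In (ii), the set $\Delta/S$ is infinite, because each coset moves $1$ within a bounded set. Its Schreier graph is connected, so the products of at most $j$ elements of $\Sigma^{\pm1}$ meet at least $j+1$ cosets. Now apply (i).
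\end{proof}

\subsection{Consequences of the existence of a tight free cover}
Throughout this subsection, $G$ has a tight free cover and $\Delta$ has an $L$-quasi-action on $G$. Choose $\kappa\geq1$ such that $2^{n+\kappa}\geq\max(L\ell_n,4L^2)$ for all $n$.

By Theorem~\ref{Thm:BoundaryGeneral}(ii), each element of $\Delta$ maps each cylinder of level $n+\kappa$ into a cylinder of level $n$. The action on $\partial T$ is therefore uniformly bi-Lipschitz. A translate of a cylinder of level $n$ is a union of cylinders of level $n+\kappa$, and it lies in one cylinder of level $\max(n-\kappa,0)$. With $B=2^{p^{2\kappa}}$, we obtain:
\begin{equation}\label{Eq:Overlap}
\text{for $u,v\in\level n$, at most $B$ distinct translates of $\partial T_v$ meet $\partial T_u$.}
\end{equation}
In particular, the stabilizer $\Delta_v$ of $\partial T_v$ has index at most $Bp^n$. We write
\[o_v(\delta)=(\delta\cdot1)_v.\]

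\begin{lemma}\label{Lemma:Factor}
There is $L'$, depending only on $L$, such that for every vertex $v$ the group $\Delta_v$ has an $L'$-quasi-action $*_v$ on $G$ satisfying
\[\delta*_v1=o_v(\delta)\qquad\text{and}\qquad\dist\bigl((\delta\cdot x)_v,\delta*_vx_v\bigr)\leq L'.\]
\end{lemma}
\begin{proof}
Let $v\in\level n$ and $\delta\in\Delta_v$. Every descendant of $v$ in $\level{n+\kappa}$ is attached to $v$. Combining~\eqref{Eq:Split} with Lemma~\ref{Lemma:Basic}(ii) for the level $\kappa$, we get
\[\dist\bigl((\delta\cdot x)_v,(\delta\cdot y)_v\bigr)\leq C\bigl(\dist(x_v,y_v)+1\bigr),\]
where $C$ depends only on $L$. For each $t\in G$ choose $\hat t\in G$ with $\hat t_v=t$, taking $\hat1=1$, and put $\delta*_vt=(\delta\cdot\hat t)_v$. All the assertions follow from the displayed inequality.
\end{proof}

From now on, $M=M(L',2)$. This constant does not depend on the vertex, which is what makes length reduction possible.

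\begin{lemma}\label{Lemma:Bounded}
For every vertex $u$ and every $D$, there is a level $k$ below $u$ with the following property. If a subgroup $\Lambda\leq\Delta_u$ preserves each cylinder of level $k$ in $\partial T_u$ and is generated by elements $\delta$ with $\abs{o_u(\delta)}\leq D$, then $o_u(\Lambda)$ is bounded.
\end{lemma}
\begin{proof}
There is $D'$, depending only on $L'$ and $D$, such that $\abs{o_u(\delta)}\leq D'$ whenever $\delta$ is a product of at most $M$ such generators and their inverses. Let $k$ be $j$ levels below $u$, where $2^j\geq D'$. By Lemma~\ref{Lemma:Basic}(i), these products satisfy $\abs{o_w(\delta)}\leq2$ for every descendant $w\in\level k$ of $u$. Lemma~\ref{Lemma:Discrete}(ii), applied to the restriction of $*_w$ to $\Lambda$, shows that $o_w(\Lambda)$ is bounded. Hence $o_u(\Lambda)$ is bounded by Lemma~\ref{Lemma:Basic}(ii).
\end{proof}

We first deal with torsion. A path in the Cayley graph of $G$ \emph{activates} a vertex $v$ if it passes through an element $x$ with $\abs{x_v}>1$. Let $\operatorname{act}(t)$ be the supremum, over all $n$ and all paths of length at most $t$ starting at $1$, of the number of activated vertices in $\level n$.

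\begin{theorem}\label{Thm:Torsion}
Suppose that $G$ has a tight free cover and that $\operatorname{act}(t)=o(t)$. Then every quasi-action of a cyclic group on $G$ has bounded orbits.
\end{theorem}
\begin{proof}
Let $\Delta=\gen\gamma$, and suppose that $\Delta\cdot1$ is unbounded. Call a clopen set $U$ \emph{large} if $\Delta\cdot1$ is unbounded for $\dist_U$. A finite union of clopen sets is large if and only if one of them is. By Theorem~\ref{Thm:BoundaryGeneral}(iii), translates of large sets are large. Let $A_n$ be the set of those $v\in\level n$ for which $\partial T_v$ is large. It is not empty.

Let $v\in A_n$. Each translate of $\partial T_v$ meets $\partial T_u$ for some $u\in A_n$. By~\eqref{Eq:Overlap}, we therefore have $\Delta_v=\gen{\gamma^q}$ with $1\leq q\leq B\abs{A_n}$. The set $o_v(\Delta_v)$ is unbounded, since $\Delta\cdot1$ lies in a bounded neighbourhood of $\Delta_v\cdot1$. Lemma~\ref{Lemma:Discrete}(ii), applied to $*_v$, gives an integer $j$ such that
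\[\abs j\leq MB\abs{A_n}\qquad\text{and}\qquad\abs{o_v(\gamma^j)}>2.\]

Consecutive points of the sequence $(\gamma^j\cdot1)_{j\in\Z}$ are at distance at most $D=L\abs{\gamma\cdot1}+L$. Thus two paths starting at $1$, each of length at most $t_n=DMB\abs{A_n}$, together activate all of $A_n$. Hence
\[\frac{t_n}{DMB}=\abs{A_n}\leq2\operatorname{act}(t_n).\]
On the other hand, $\abs{o_v(\gamma^j)}>2$ forces $t_n>2^n$, by Lemma~\ref{Lemma:Basic}(i). For large $n$ this contradicts $\operatorname{act}(t)=o(t)$.
\end{proof}

For the rest of the subsection, $\Delta=\Gamma$ is a finitely generated group for which $\gamma\mapsto\gamma\cdot1$ is a quasi-isometry. We will repeatedly use the following consequence of Lemma~\ref{Lemma:Basic}(ii):
\begin{equation}\label{Eq:Dense}
\text{if $\Gamma_0\leq\Gamma$ has finite index, then $(o_u)_{u\in\level n}(\Gamma_0)$ is coarsely dense in $G^{\level n}$.}
\end{equation}

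A priori, $\Gamma$ could behave like an irreducible lattice in the product of the factors. The next lemma excludes this on the boundary. The first half of its proof adapts an argument of Caprace and Monod~\cite{CM} on residually discrete groups.

\begin{lemma}\label{Lemma:Finite}
For every vertex $v$ and every $\rho$, the elements $\gamma\in\Gamma_v$ with $\abs{o_v(\gamma)}\leq\rho$ induce only finitely many homeomorphisms of $\partial T_v$.
\end{lemma}
\begin{proof}
Let $S\leq\Gamma_v$ be given by Lemma~\ref{Lemma:Discrete}(i) for $*_v$. It suffices to show that a subgroup of finite index of $S$ acts trivially on $\partial T_v$.

Let $\Sigma$ be a finite symmetric generating set of $\Gamma_v$. For $\sigma\in\Sigma$, the set $o_v(S\sigma)$ is bounded, so the $S$-orbit of the coset $\sigma S$ is finite. Hence
\[S'=S\cap\bigcap_{\sigma\in\Sigma}\sigma S\sigma^{-1}\]
has finite index in $S$.

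For each level $k$ below $v$, let $E_k$ be the largest normal subgroup of $\Gamma_v$ that preserves every cylinder of level $k$ in $\partial T_v$, and let $S_k=S\cap E_k$. These subgroups have finite index in $\Gamma_v$ and in $S$ respectively. The subgroups $S_kS'$ decrease and contain $S'$, so they are constant from some level $k_0$ on.

We claim that $S_{k_0}E_k$ is normal in $\Gamma_v$ for every $k\geq k_0$. Write a given element of $S_{k_0}$ as $ss'$, with $s\in S_k$ and $s'\in S'$. Then $s'\in E_{k_0}$. For $\sigma\in\Sigma$, we get $\sigma s\sigma^{-1}\in E_k$ and $\sigma s'\sigma^{-1}\in S\cap E_{k_0}=S_{k_0}$. This proves the claim.

Suppose that some $e\in S_{k_0}$ acts non-trivially on $\partial T_v$. Choose a cylinder $U=\partial T_u\subseteq\partial T_v$ that is disjoint from $e^{-1}U$. Let $k\geq k_0$ be a level below $u$, and let $t\in G$. In the rest of the proof, \emph{bounded} means bounded independently of $k$ and $t$.

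By~\eqref{Eq:Dense}, there is $\lambda\in\Gamma_v$ such that $o_u(\lambda)$ is at bounded distance from $t$, while all other coordinates of $\lambda\cdot1$ on the level of $u$ are bounded. Then $\dist_{e^{-1}U}(1,\lambda\cdot1)$ is bounded. By Theorem~\ref{Thm:BoundaryGeneral}(iii), so is $o_u(e\lambda)$.

The claim allows us to write $e\lambda=z\lambda s$, with $z\in E_k$ and $s\in S$. Since $o_v(S)$ is bounded, $o_v(z\lambda)$ is at bounded distance from $o_v(e\lambda)$. Hence $o_u(z\lambda)$ is bounded. As $z\in\Gamma_u$, Lemma~\ref{Lemma:Factor} shows that $z*_ut$ is bounded. Thus $o_u(z^{-1})$ is at bounded distance from $t$.

Apply this to the vertices $t_0=1,t_1,t_2,\dots$ of a geodesic ray in $G$. We obtain elements $z_0=1,z_1,z_2,\dots$ of $E_k$ with $o_u(z_i)$ at bounded distance from $t_i$. There is then a constant $D$, independent of $k$, such that $\abs{o_u(z_i^{-1}z_{i+1})}\leq D$ for all $i$. The elements $z_i^{-1}z_{i+1}$ generate a subgroup of $E_k$ on which $o_u$ is unbounded. For large $k$, this contradicts Lemma~\ref{Lemma:Bounded}. Hence $S_{k_0}$ acts trivially on $\partial T_v$.
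\end{proof}

\begin{theorem}\label{Thm:Structure}
Let $G$ have a tight free cover, and let $\Gamma$ be a finitely generated group quasi-isometric to $G$. Let $Q$ be the kernel and $\bar\Gamma$ the image of the action of $\Gamma$ on $\partial T$.
\begin{enumerate}[(i)]
\item For every $n$, the groups $\Rist_{\bar\Gamma}(\partial T_v)$ with $v\in\level n$ are infinite and finitely generated, and their product has finite index in $\bar\Gamma$.
\item $Q$ is the largest locally finite normal subgroup of $\Gamma$.
\item $\bar\Gamma$ is residually finite, and its orbit closures partition $\partial T$. Its restriction to any open orbit closure is a branch group.
\item If $\Gamma$ is just infinite, then it is a branch group.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Let $\Gamma_0=\bigcap_{u\in\level n}\Gamma_u$, which has finite index in $\Gamma$. Fix $v\in\level n$, put $V=\partial T_v$, and let $K\leq\Gamma_0$ consist of the elements acting trivially outside $V$.

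By~\eqref{Eq:Dense}, there is $\rho$ with the following property: for every $\gamma\in\Gamma_0$, some $\beta\in\Gamma_0$ satisfies $\dist(o_v(\beta),o_v(\gamma))\leq\rho$ and $\abs{o_u(\beta)}\leq\rho$ for all other $u\in\level n$. Lemma~\ref{Lemma:Finite}, applied to these $u$, shows that the elements $\beta$ lie in finitely many cosets $K\beta_i$. Applied to $v$, it shows that the restrictions of the elements $\beta^{-1}\gamma$ to $V$ lie in a finite set. Hence $K|_V$ has finite index in $\Gamma_0|_V$.

The image of $\Gamma_0$ in $\bar\Gamma$ embeds in the product of its restrictions to the cylinders of level $n$. So the product of the rigid stabilizers has finite index in $\bar\Gamma$, and its direct factors are finitely generated. If $\Gamma_0|_V$ were finite, a finitely generated subgroup of finite index of $\Gamma$ would act trivially on $V$. By Lemma~\ref{Lemma:Bounded}, $o_v$ would be bounded on that subgroup, contrary to~\eqref{Eq:Dense}.

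(ii) By Lemma~\ref{Lemma:Bounded} at the root, a finitely generated subgroup of $Q$ has bounded orbits, and so is finite. Conversely, let $g\in\bar\Gamma$ be non-trivial, and choose a cylinder $V$ disjoint from $gV$. As $r$ runs over a finite generating set of $\Rist_{\bar\Gamma}(V)$, the commutators $grg^{-1}r^{-1}$ preserve $V$ and act on it as $r^{-1}$. They generate an infinite group by (i). Hence the normal closure of $g$ is not locally finite.

(iii) Let $\mathcal P_n$ be the partition of $\partial T$ generated by all translates of cylinders of level $n$. It is invariant. Each of its pieces lies in a cylinder of level $n$ and is a union of cylinders of level $n+\kappa$. The pieces of the partitions $\mathcal P_n$, for $n$ divisible by $\kappa+1$, form a locally finite rooted tree with boundary $\partial T$, in which each vertex has at least two children. The group $\bar\Gamma$ acts faithfully on this tree, which gives the first two assertions. An open orbit closure is a single orbit of pieces of $\mathcal P_n$ for all large $n$. The restriction of $\bar\Gamma$ to it is therefore level-transitive, and it is branch by (i).

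(iv) As $\Gamma$ is finitely generated and infinite, $Q$ has infinite index, so $Q$ is trivial. If there were several orbit closures, then some $\mathcal P_n$ would have several orbits, and there would be a proper non-empty invariant clopen set. By (i), the kernel of the restriction to this set would be non-trivial and of infinite index. So $\partial T$ is an orbit closure, and (iii) applies.
\end{proof}

On the binary tree we can say more, thanks to the following estimate.

\begin{lemma}\label{Lemma:Diameter}
Fix a finite generating set of $\Gamma$. There is $\varepsilon>0$ such that, for all large $n$ and all $v\in\level n$, the Schreier graph of $\Gamma/\Gamma_v$ has diameter at least $\varepsilon2^n$. If $p=2$, then $\Gamma$ has finitely many orbit closures in $\partial T$.
\end{lemma}
\begin{proof}
If the diameter is $D$, then $\Gamma_v$ is generated by elements of length at most $2D+1$. By~\eqref{Eq:Dense} and Lemma~\ref{Lemma:Discrete}(ii), some $\gamma$ of length at most $M(2D+1)$ satisfies $\abs{o_v(\gamma)}>2$. Then $\abs{\gamma\cdot1}>2^n$ by Lemma~\ref{Lemma:Basic}(i). Since the orbit map is Lipschitz, the first assertion follows.

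In particular, $\partial T_v$ has at least $\varepsilon2^n$ translates, and the orbit of a point of $\partial T_v$ meets all of them. By~\eqref{Eq:Overlap}, every orbit meets at least $\varepsilon2^n/B$ cylinders of level $n$. If $p=2$, then every orbit closure has uniform measure at least $\varepsilon/B$. Distinct orbit closures are disjoint, so there are finitely many.
\end{proof}

\section{Free covers for the Grigorchuk group and for GGS groups}\label{Sec:Examples}
\subsection{Construction of the covers}
For $\Grig$, we follow~\cite{GH} and take
\[F=\gen{a,b,c,d\mid a^2,b^2,c^2,d^2,bcd,(ad)^4}=\gen{a,d}*_{\gen d}\{1,b,c,d\},\]
with generators $a,b,c,d$. For a GGS group, we take $F=\gen a*\gen b\cong\Z/p\Z*\Z/p\Z$, with the non-trivial powers of $a$ and of $b$ as generators. In both cases, the formulas of Section~\ref{Sec:Reminders} respect the defining relations and define $\psi$. For $\Grig$, note that $\psi((ad)^2)=(b,b)$. We call the powers of $a$ \emph{rooted} and the other generators \emph{directed}.

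\begin{proposition}\label{Prop:Cover}
If $G$ is $\Grig$ or a GGS group with non-constant defining vector, then $F$ is a free cover of $G$.
\end{proposition}
\begin{proof}
The two finite vertex groups of $F$ embed in $G$. So $N$ contains no generator and acts freely on the Bass--Serre tree. It is non-trivial, because a branch group is not virtually free. It is not cyclic, because $F$ is virtually a non-abelian free group and $N$ is normal. This proves (A).

A geodesic word alternates between rooted and directed letters. A directed letter contributes at most one letter to a given coordinate, and a rooted letter contributes none. This proves (C).

Let $P$ be the image under $\psi$ of the stabilizer of $\level1$. It maps onto $F$ in every coordinate. Hence
\[I=\{g\in F\mid(g,1,\dots,1)\in P\}\]
is normal in $F$, and conjugation by $a$ gives $I^X\leq P$. To prove (B), it remains to show that $I$ has finite index and contains $N$.

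For $\Grig$ we have $b\in I$. The normal closure of $b$ has index $8$ in $F$, and also in $\Grig$ (see~\cite[Chapter~VIII]{dlH}). So the normal closure of $b$ in $F$ contains $N$.

For a GGS group, we have $[F:\gamma_3(F)]\leq p^3$, while $[G:\gamma_3(G)]=p^3$ by~\cite[Theorem~2.1]{FZ}. So $N\leq\gamma_3(F)$, and it suffices to show that $\gamma_3(F)\leq I$. The corresponding fact in $G$ is proved in~\cite{FZ}; we check it in $F$.

Put $\beta_j=a^jba^{-j}$. Its coordinate at $j$ is $b$, and its coordinate at $x\neq j$ is $a^{e_{x-j}}$. Choose $i$ with $e_{-i}\neq0$. The commutator $[\beta_0,\beta_i]$ is supported on $\{0,i\}$, and its coordinate $[b,a^{e_{-i}}]$ at $0$ normally generates $[F,F]$. If $e_i=0$, then its coordinate at $i$ is trivial, and $[F,F]\leq I$.

Suppose that $e_i\neq0$. For $t\notin\{0,-i\}$, the element $\beta_{-t}\beta_0^{-e_{t+i}/e_i}$ is trivial at $i$ and has coordinate $a^{e_t}b^{-e_{t+i}/e_i}$ at $0$. If the vectors $(e_t,e_{t+i})$ span $\mathbf F_p^2$, then these coordinates normally generate $F$. Taking commutators of elements of $P$ that are trivial at $i$ with elements of $P$ supported on $\{0,i\}$, we then obtain $\gamma_3(F)\leq I$.

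If these vectors do not span, then there is $\lambda$ with $e_{ki}=\lambda^{k-1}e_i$ for $1\leq k\leq p-1$. Here $\lambda\neq0$ because $e_{-i}\neq0$, and $\lambda\neq1$ because the defining vector is not constant. If $p\geq5$, the previous paragraph applies with $2i$ in place of $i$, since
\[(e_i,e_{3i})=e_i(1,\lambda^2)\qquad\text{and}\qquad(e_{-i},e_i)=e_{-i}(1,\lambda)\]
are independent. If $p=3$, then $b=(b,h,h^{-1})$ with $h=a^{\pm1}$. In this case
\[\beta_0\beta_1=(bh^{-1},hb,1)\qquad\text{and}\qquad\beta_1^{-1}\beta_2=(h^2,(hb)^{-1},h^{-1}b).\]
Their commutator is $([bh^{-1},h^2],1,1)$, so again $[F,F]\leq I$.
\end{proof}

\subsection{Lengths in the covers}
We use a substitution $\sigma$ on words. For $\Grig$, it is Lysenok's substitution~\cite{Lys}
\[a\mapsto aca,\qquad b\mapsto d,\qquad c\mapsto b,\qquad d\mapsto c.\]
For a GGS group, we choose $i$ with $e_{-i}\neq0$, and with $e_i=0$ if the group is asymmetric. We then put
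\[\sigma(a^k)=a^ib^{k/e_{-i}}a^{-i},\qquad\sigma(b^k)=b^k.\]
In all cases, $\sigma(s)$ fixes $\level1$ and has coordinate $s$ at $0$. A rooted letter is replaced by two rooted letters and one directed letter, and a directed letter by a directed letter. So $\sigma^n$ sends each letter to a word of length less than $2^{n+1}$.

\begin{lemma}\label{Lemma:Short}
Every $u\in\level n$ is the image of $0^n$ under an element of length at most $2^{n+1}$.
\end{lemma}
\begin{proof}
The word $\sigma^j(a^k)$ fixes $0^j$ and has coordinate $a^k$ there. Applying one such word for each $j=0,\dots,n-1$, we can turn the letters of $u$ into zeros one after the other. The total length is less than $2^{n+1}$.
\end{proof}

\begin{proposition}\label{Prop:Tight}
The covers of $\Grig$ and of the asymmetric GGS groups are tight.
\end{proposition}
\begin{proof}
Let $x\in X$ be non-zero. We claim that $s\mapsto\sigma(s)_x$ defines a homomorphism on $F$ that kills $N$. For $\Grig$, it sends $a,b,c,d$ to $d,1,a,a$. This respects the relations and kills the normal closure of $b$, which contains $N$. For an asymmetric GGS group, it takes values in $\gen b$ if $x=i$, and in $\gen a$ otherwise. It therefore kills $[F,F]$, which contains $N$.

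Consequently, for a word $s$ representing an element of $N$, the word $\sigma^n(s)$ represents an element of $N$ with coordinate $s$ at $0^n$ and trivial coordinates on the rest of $\level n$.

Let $u\in\level n$, and choose $g$ with $g\,0^n=u$ and $\abs g\leq2^{n+1}$. Then $\abs{g_u}\leq3$. The element $g\,\sigma^n(g_u^{-1}sg_u)\,g^{-1}$ has coordinate $s$ at $u$ and trivial coordinates elsewhere on $\level n$. Its length is at most $2^{n+1}(\abs s+8)$.
\end{proof}

\begin{lemma}\label{Lemma:Activity}
The group $\Grig$ satisfies $\operatorname{act}(t)=o(t)$.
\end{lemma}
\begin{proof}
Let $\xi=0^\infty$. Bartholdi and Erschler~\cite[Section~4]{BE} proved that there are constants $C$ and $\eta<1$ such that, for every word $s_1\cdots s_t$ in $a,b,c,d$ with $t\geq1$, the \emph{inverted orbit}
\[\{s_1\cdots s_j\,\xi\mid0\leq j\leq t\}\]
has at most $Ct^\eta$ elements. Suppose that $v\in\level n$ is not a prefix of any point of this set. By~\eqref{Eq:Cocycle}, each $(s_1\cdots s_j)_v$ is a product of coordinates of generators at vertices of $\level n$ other than $0^n$. These coordinates lie in $\{1,a\}$, so $v$ is not activated. Hence $\operatorname{act}(t)\leq Ct^\eta$.
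\end{proof}

\subsection{Proofs of the main theorems}
Theorem~\ref{Thm:Boundary} follows from Proposition~\ref{Prop:Cover} and Theorem~\ref{Thm:BoundaryGeneral}. Theorem~\ref{Thm:Branch} follows from Proposition~\ref{Prop:Tight} and Theorem~\ref{Thm:Structure}.

\begin{proof}[Proof of Theorem~\ref{Thm:Grig}]
By Proposition~\ref{Prop:Tight}, Lemma~\ref{Lemma:Activity} and Theorem~\ref{Thm:Torsion}, every cyclic subgroup of $\Gamma$ has bounded orbits in $\Grig$. As the orbit map of $\Gamma$ is a quasi-isometry, every cyclic subgroup is finite.

Let $Q$ and $\bar\Gamma$ be as in Theorem~\ref{Thm:Structure}. By Lemma~\ref{Lemma:Diameter}, there are finitely many orbit closures $Z_1,\dots,Z_r$, so each of them is open. The restriction $B_i$ of $\bar\Gamma$ to $Z_i$ is a finitely generated torsion branch group, and is therefore just infinite. The group $\bar\Gamma$ embeds in $B_1\times\dots\times B_r$.

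Choose $n$ such that every $Z_i$ is a union of cylinders of level $n$. By Theorem~\ref{Thm:Structure}(i), the product of the groups $\Rist_{\bar\Gamma}(Z_i)$ has finite index in $\bar\Gamma$. So each $\Rist_{\bar\Gamma}(Z_i)$ has finite index in $B_i$, and the embedding has finite index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Distinct}]
An infinite finitely generated subgroup of $\Grig$ is commensurable with $\Grig$~\cite{GW}, and one of $G_p$ is commensurable with a direct power of $G_p$~\cite[Theorems~1.2 and~1.4]{FL}. So it suffices to compare these groups.

Suppose that $f\colon G_p^j\to G_q^k$ is a quasi-isometry, where $p>q$ are odd primes. Then $p\geq5$, so the cover of $G_p$ is tight. Hence there is $\kappa$ such that Proposition~\ref{Prop:Split} applies with $m=n+\kappa$ for all $n$. Since $\partial f$ is a homeomorphism, Theorem~\ref{Thm:BoundaryGeneral}(ii) shows that every vertex of level $n$ has a vertex of level $n+\kappa$ attached to it. Thus $jp^n\leq kq^{n+\kappa}$ for all $n$, which is absurd.

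Suppose now that $\Gamma=G_p^k$ is quasi-isometric to $\Grig$, and let $T$ be the binary tree. By Theorem~\ref{Thm:BoundaryGeneral}, the resulting action of $\Gamma$ on $\partial T$ is conjugate to its standard action on $k$ copies of the boundary of the $p$-ary tree. We identify these two spaces.

Fix $j$. For $n$ large and $v\in\level n$, the translates of $\partial T_v$ are uniformly small, so each of them lies in a single $p$-ary cylinder of level $j$. By Lemma~\ref{Lemma:Short}, every ball of radius $2^{j+2}$ in the Schreier graph of $\Gamma/\Gamma_v$ then has at least $p^j$ vertices. By Lemma~\ref{Lemma:Diameter}, this graph contains at least $\varepsilon2^{n-j-4}$ disjoint such balls, centred along a geodesic. It has at most $B2^n$ vertices by~\eqref{Eq:Overlap}. Hence $\varepsilon(p/2)^j\leq16B$ for every $j$, which is absurd because $p\geq3$.
\end{proof}

\begin{thebibliography}{99}
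\bibitem{BE} L. Bartholdi and A. Erschler, \emph{Growth of permutational extensions}, Invent. Math. 189 (2012).
\bibitem{BGH} M. G. Benli, R. Grigorchuk and P. de la Harpe, \emph{Amenable groups without finitely presented amenable covers}, Bull. Math. Sci. 3 (2013).
\bibitem{Bow} B. H. Bowditch, \emph{Continuously many quasi-isometry classes of 2-generator groups}, Comment. Math. Helv. 73 (1998).
\bibitem{CM} P.-E. Caprace and N. Monod, \emph{Decomposing locally compact groups into simple pieces}, Math. Proc. Cambridge Philos. Soc. 150 (2011).
\bibitem{DK} T. Delabie and A. Khukhro, \emph{Coarse fundamental groups and box spaces}, Proc. Roy. Soc. Edinburgh Sect. A 150 (2020).
\bibitem{Ers} A. Erschler, \emph{Not residually finite groups of intermediate growth, commensurability and non-geometricity}, J. Algebra 272 (2004).
\bibitem{EZ} A. Erschler and T. Zheng, \emph{Growth of periodic Grigorchuk groups}, Invent. Math. 219 (2020).
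\bibitem{FZ} G. A. Fern\'andez-Alcober and A. Zugadi-Reizabal, \emph{GGS-groups: order of congruence quotients and Hausdorff dimension}, Trans. Amer. Math. Soc. 366 (2014).
\bibitem{FGLN} D. Francoeur, R. Grigorchuk, P.-H. Leemann and T. Nagnibeda, \emph{On the structure of finitely generated subgroups of branch groups}, arXiv:2402.15496.
\bibitem{FL} D. Francoeur and P.-H. Leemann, \emph{Subgroup induction property for branch groups}, arXiv preprint (2020).
\bibitem{Gar} A. Garrido, \emph{Abstract commensurability and the Gupta--Sidki group}, Groups Geom. Dyn. 10 (2016).
\bibitem{GT} A. Genevois and R. Tessera, \emph{Asymptotic geometry of lamplighters over one-ended groups}, Invent. Math. 238 (2024).
\bibitem{Gri84} R. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).
\bibitem{Gri85} R. Grigorchuk, \emph{Degrees of growth of $p$-groups and torsion-free groups}, Mat. Sb. 126 (1985).
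\bibitem{Gri00} R. Grigorchuk, \emph{Just infinite branch groups}, in: New horizons in pro-$p$ groups, Birkh\"auser, 2000.
\bibitem{GH} R. Grigorchuk and P. de la Harpe, \emph{Limit behaviour of exponential growth rates for finitely generated groups}, in: Essays on geometry and related topics, Monogr. Enseign. Math. 38, 2001.
\bibitem{GW} R. Grigorchuk and J. S. Wilson, \emph{A structural property concerning abstract commensurability of subgroups}, J. London Math. Soc. 68 (2003).
\bibitem{dlH} P. de la Harpe, \emph{Topics in geometric group theory}, University of Chicago Press, 2000.
\bibitem{KKL} M. Kapovich, B. Kleiner and B. Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology 37 (1998).
\bibitem{LN} Y. Lavreniuk and V. Nekrashevych, \emph{Rigidity of branch groups acting on rooted trees}, Geom. Dedicata 89 (2002).
\bibitem{Lys} I. G. Lysenok, \emph{A set of defining relations for the Grigorchuk group}, Mat. Zametki 38 (1985).
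\bibitem{Mar} A. Margolis, \emph{Discretisable quasi-actions I: Topological completions and hyperbolicity}, arXiv preprint (2022).
\bibitem{Nek} V. Nekrashevych, \emph{Palindromic subshifts and simple periodic groups of intermediate growth}, Ann. of Math. 187 (2018).
\bibitem{Rov} C. E. R\"over, \emph{Abstract commensurators of groups acting on rooted trees}, Geom. Dedicata 94 (2002).
\end{thebibliography}
\end{document}
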